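\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title[Obstacle problems and the fractional thin film equation]{A Brunn--Minkowski Inequality for Dirichlet Energies and Sharp Asymptotics for the Fractional Thin Film Equation}
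\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(n\ge1\) and \(0<s\le1\). We show that any two probability densities in \(H^s(\R^n)\) have a coupling for which the Dirichlet energy of \((-\Delta)^s\) obeys a Brunn--Minkowski inequality. The proof compares three fractional obstacle problems whose forcing terms need not be concave. We deduce the sharp entropy production inequality for the fractional thin film equation
\[
\partial_tu=\dv\bigl(u\nabla((-\Delta)^su+V)\bigr),
\]
for every uniformly convex \(V\) with bounded Hessian. For \(V=0\), every dissipative solution with finite second moment approaches the self-similar source solution at the optimal rate \(t^{-1/(n+2s+2)}\) in \(L^1\). For \(s<1\), Segatti and V\'azquez had obtained convergence only conditionally and without a rate. For quadratic \(V\), the ellipsoidal solutions of the fractional obstacle problem attract all dissipative solutions at the optimal exponential rate.
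\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let \(n\ge1\) and \(0<s\le1\), and write
\[
L:=(-\Delta)^s,\qquad N:=n+2s,\qquad \beta:=\frac1{N+2}.
\]
Our starting point is the fractional obstacle problem
\begin{equation}\label{eq:obstacle}
\min\{u,\,Lu-f\}=0\qquad\text{in }\R^n.
\end{equation}
For \(s<1\) and \(f=c-\langle Ax,x\rangle\) with \(c>0\) and \(A\) positive definite, Kitano \cite{Kitano} proved that the decaying solution is \(K(1-\langle Bx,x\rangle)_+^{1+s}\) with \(B\) positive definite. This confirmed a conjecture of Fern\'andez-Real and Yu \cite{FRY}, and he asked what convexity remains for general forcing. We establish a convexity principle for \eqref{eq:obstacle} that holds for arbitrary continuous forcing terms. We then use it to determine the long-time behavior of the fractional thin film equation
\begin{equation}\label{eq:film}
\partial_tu=\dv\bigl(u\nabla(Lu+V)\bigr),\qquad u\ge0,
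\end{equation}
whose equilibria solve \eqref{eq:obstacle} with \(f=c-V\).

Let \(\cP\) be the set of Borel probability measures on \(\R^n\). Let \(\cP_2\) consist of those for which \(m_2(\mu):=\int|x|^2\,d\mu\) is finite, and let \(W_2\) be the Wasserstein distance. We identify absolutely continuous measures with their densities. Set
\[
[u]^2:=(2\pi)^{-n}\int_{\R^n}|\xi|^{2s}|\hat u(\xi)|^2\,d\xi,
\qquad E(u):=\tfrac12[u]^2 .
\]
For \(\mu\in\cP\), the energy \(E(\mu)\) is finite exactly when \(\mu\in H^s=H^s(\R^n)\).

Already for \(s=1\), the energy \(E\) is not convex along optimal transport \cite{CSl}. The first result shows that convexity is restored by a different choice of coupling.

\begin{theorem}[Brunn--Minkowski inequality for the energy]\label{thm:BM}
Let \(u_0,u_1\in\cP\cap H^s\) and \(0<\theta<1\). There is a coupling \(\pi\) of \(u_0\) and \(u_1\) whose image \(u_\theta\) under \((x,y)\mapsto(1-\theta)x+\theta y\) satisfies
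\begin{equation}\label{eq:BM}
E(u_\theta)\le(1-\theta)E(u_0)+\theta E(u_1).
\end{equation}
\end{theorem}

Write \(E(X)\) for the energy of the law of a random vector \(X\), so that \(E(\ell X)=\ell^{-N}E(X)\) for \(\ell>0\). After rescaling to equal energies, \eqref{eq:BM} says that any two laws of finite energy can be coupled so that
\[
E(X+Y)^{-1/N}\ge E(X)^{-1/N}+E(Y)^{-1/N}.
\]

We next consider potentials such that
\begin{equation}\label{eq:V}
V\in C^2(\R^n),\qquad D^2V\text{ is bounded},\qquad D^2V\ge\lambda\,\mathrm{Id},\quad\lambda>0.
\end{equation}
The free energy
\[
F_V(u):=E(u)+\int Vu
\]
has a unique minimizer \(u_V\) in \(\cP_2\). Its dissipation along \eqref{eq:film} is
\[
I_V(u):=\int u\,|\nabla(Lu+V)|^2,
\]
understood in the weak sense of \eqref{eq:I} below.

\begin{theorem}[Sharp entropy production inequality]\label{thm:EEP}
Assume \eqref{eq:V}. Every \(u\in\cP_2\cap H^s\) satisfies
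\begin{equation}\label{eq:lower}
\tfrac12\max\bigl\{[u-u_V]^2,\ \lambda W_2^2(u,u_V)\bigr\}\le F_V(u)-F_V(u_V).
\end{equation}
If also \(u\in H^1\cap H^{2s}\), then
\begin{equation}\label{eq:EEP}
F_V(u)-F_V(u_V)\le\frac1{2\lambda}\,I_V(u).
\end{equation}
In particular, \(u_V\) is the only such density with \(I_V(u)=0\).
\end{theorem}

The space \(H^1\cap H^{2s}\) excludes the boundary behavior \(\operatorname{dist}^s\), so it expresses a zero contact angle condition.

For \(V=0\), equation \eqref{eq:film} has the source solution
\begin{equation}\label{eq:source}
\cU(x,t)=t^{-n\beta}K\bigl(R^2-t^{-2\beta}|x|^2\bigr)_+^{1+s},
\end{equation}
where \(K,R>0\) depend only on \(n\) and \(s\). Here \(\cU(t)=\cU(\cdot,t)\) is the minimizer \(u_V\) for the potential \(\frac{\beta}{2t}|x|^2\).

By a \emph{dissipative solution} of \eqref{eq:film} we mean a weak solution that lies in \(H^1\cap H^{2s}\) for almost every time and satisfies the strong energy inequality. The precise notion is Definition~\ref{def:solution}. Such solutions exist for all data in \(\cP_2\cap H^s\) by Proposition~\ref{prop:existence}.

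\begin{theorem}[Convergence to the source solution]\label{thm:source}
Let \(u\) be a dissipative solution of \eqref{eq:film} with \(V=0\) and initial datum \(\mu_0\in\cP_2\). For every \(t>0\),
\begin{gather}
E(u(t))\le E(\cU(t)),\qquad W_2^2(u(t),\cU(t))\le m_2(\mu_0),\label{eq:source1}\\
[u(t)-\cU(t)]^2\le\frac{\beta\,m_2(\mu_0)}{t},\qquad
\|u(t)-\cU(t)\|_{L^1}\le C_{n,s}\,\frac{m_2(\mu_0)^{1/2}}{t^{\beta}}.\label{eq:source2}
\end{gather}
In particular, \(\cU\) is the only dissipative solution with initial datum \(\delta_0\).
\end{theorem}

\begin{theorem}[Convergence under confinement]\label{thm:confined}
Assume \eqref{eq:V}, and let \(u\) be a dissipative solution of \eqref{eq:film} with initial datum \(u_0\in\cP_2\cap H^s\). For every \(t>0\),
\[
F_V(u(t))-F_V(u_V)\le e^{-2\lambda t}\bigl(F_V(u_0)-F_V(u_V)\bigr).
\]
If \(s<1\) and \(V=\frac12\langle Ax,x\rangle\), then \(u_V\) is one of the ellipsoidal profiles \(K(1-\langle Bx,x\rangle)_+^{1+s}\) of \cite{Kitano}.
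\end{theorem}

\begin{remark}[Sharpness]\label{rem:sharp}
The constant in \eqref{eq:EEP} and the rate in Theorem~\ref{thm:confined} are attained for every quadratic \(V\), with \(\lambda\) the least eigenvalue of \(D^2V\). Translates of \(\cU\) give equality in \eqref{eq:source1} and show that the powers of \(t\) in \eqref{eq:source2} are optimal. This is checked at the end of Section~\ref{sec:film}.
\end{remark}

For \(s=1\), convergence to the source solution with the optimal rate is due to Carrillo and Toscani \cite{CT} when \(n=1\), and to Matthes, McCann and Savar\'e \cite{MMS} in all dimensions. Their arguments treat \(V=\frac\lambda2|x|^2\) and rest on an exact relation between the thin film equation and a porous medium equation. For general \(V\), Theorems~\ref{thm:EEP} and~\ref{thm:confined} appear to be new even when \(s=1\), as does Theorem~\ref{thm:BM}.

For \(s<1\), equations of this type arise in hydraulic fracture \cite{IM}. Segatti and V\'azquez \cite{SV} constructed weak solutions of \eqref{eq:film} and found \eqref{eq:source} by solving \eqref{eq:obstacle}. They proved convergence to this profile under an additional hypothesis on the positivity set of the limit, and without a rate. Lisini \cite{Lisini} constructed solutions by minimizing movements, and Segatti and Taranets \cite{ST} studied finite speed of propagation for a nonlocal thin film equation. We know of no earlier rate of convergence to \eqref{eq:source} for any \(s<1\) and any \(n\).

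The proof of Theorem~\ref{thm:BM} begins with a pointwise comparison of the \(1/(1+2s)\)-th powers of the solutions of three obstacle problems. This is a concavity maximum principle in the tradition of Korevaar \cite{Korevaar}, Kennington \cite{Kennington} and Borell \cite{Borell}. The closest nonlocal result is the theorem of Liu, Shi and Zhang \cite{LSZ}, which followed work of Kulczycki \cite{Kulczycki} and of Li and Shi \cite{LS}. It includes the concavity of \(u^{1/(1+2s)}\) for the Poisson problem with a positive concave right-hand side in a convex domain. Our forcing terms are dual variables, so we cannot assume that they are concave or that the supports are convex. We therefore prove the comparison from scratch.

Integrating the comparison in space and in an additive constant gives a Pr\'ekopa--Leindler inequality for the optimal value of the obstacle problem. Theorem~\ref{thm:BM} is its dual. The analogous duality for the Boltzmann entropy is known \cite{CL}. The passage from convexity to \eqref{eq:EEP} is modeled on \cite{McCann,OV,BL}; the point here is that it does not require the coupling to be optimal. The use of energy and second moment together in Theorem~\ref{thm:source} follows the treatment of nonlinear diffusion in \cite{CT2}.

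Section~\ref{sec:preliminaries} collects facts about the obstacle problem and the flux \(u\nabla Lu\). Section~\ref{sec:comparison} contains the comparison, and Section~\ref{sec:coupling} proves Theorem~\ref{thm:BM}. Theorem~\ref{thm:EEP} is proved in Section~\ref{sec:EEP}, and Theorems~\ref{thm:source} and~\ref{thm:confined} in Section~\ref{sec:film}. Section~\ref{sec:beyond} lists what the method leaves open.

\section{Preliminaries}\label{sec:preliminaries}

We write \(\langle\cdot,\cdot\rangle_s\) for the bilinear form associated with \([\,\cdot\,]^2\), and \(\rho_\eps\) for a standard even mollifier supported in \(B_\eps\). For \(s<1\),
\[
Lv(x)=c_{n,s}\,\mathrm{P.V.}\int_{\R^n}\frac{v(x)-v(x+h)}{|h|^{n+2s}}\,dh .
\]
Narrow convergence in \(\cP\) implies pointwise convergence of Fourier transforms. By Fatou's lemma, \(E\) is narrowly lower semicontinuous. Splitting the frequency space also gives two standard facts: a narrowly convergent sequence in \(\cP\) that is bounded in \(H^s\) converges in \(L^2\), and
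\begin{equation}\label{eq:Nash}
\|g\|_{L^2}\le C[g]^{n/N}\|g\|_{L^1}^{2s/N}.
\end{equation}

We use the following classical inequalities; see \cite{Gardner}.

\begin{proposition}[Brunn--Minkowski and Pr\'ekopa--Leindler]\label{prop:classical}
Let \(0<\theta<1\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item Nonempty compact sets \(S_0,S_1\subset\R\) satisfy
\[
|(1-\theta)S_0+\theta S_1|\ge(1-\theta)|S_0|+\theta|S_1|.
\]
\item If \(H,H_0,H_1\ge0\) are integrable on \(\R^k\) and
\[
H((1-\theta)X+\theta Y)\ge H_0(X)^{1-\theta}H_1(Y)^\theta
\]
for all \(X,Y\), then \(\int H\ge(\int H_0)^{1-\theta}(\int H_1)^\theta\).
\end{enumerate}
\end{proposition}

For \(s<1\) we pose the obstacle problem in an open ball \(\Omega\). Let
\[
\cK:=\{u\in H^s:\ u\ge0,\ u=0\text{ a.e.\ outside }\Omega\},
\]
and for \(f\in C(\overline\Omega)\) define
\begin{equation}\label{eq:T}
\cT(f):=\max_{u\in\cK}\Bigl\{\int fu-E(u)\Bigr\}\ge0 .
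\end{equation}
The maximizer is unique, and we denote it by \(u[f]\). The functional \(\cT\) is convex and continuous on \(C(\overline\Omega)\).

\begin{lemma}[The obstacle problem in a ball]\label{lem:obstacle}
Let \(s<1\) and \(f\in C(\overline\Omega)\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(u[f]\) is continuous on \(\R^n\), depends continuously on \(f\) in the uniform norm, and satisfies \(Lu[f]\ge f\) weakly in \(\Omega\).
\item If \(f\) is smooth, then \(u[f]\) is smooth in \(\{u[f]>0\}\) and \(Lu[f]=f\) pointwise there.
\item \(\displaystyle\cT(f)=\int_0^\infty\!\!\int_{\R^n}u[f-c]\,dx\,dc\).
\end{enumerate}
\end{lemma}

\begin{proof}
The function \(u=u[f]\) satisfies
\[
\langle u,v-u\rangle_s\ge\int f(v-u)\qquad\text{for all }v\in\cK .
\]
Hence \(Lu\ge f\) in \(\Omega\), and \(f\mapsto u[f]\) is Lipschitz with values in \(H^s\).

We recall the Lewy--Stampacchia argument. Let \(0\le\varphi\in C_c^\infty(\Omega)\) and \(g=(\eps\varphi-u)_+\). Since \(\langle h,h_+\rangle_s\ge[h_+]^2\) for every \(h\in H^s\),
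\[
\langle u,g\rangle_s\le\eps[\varphi][g]-[g]^2\le\eps^2[\varphi]^2 .
\]
The choice \(v=u-\eps\varphi+g\) gives \(\eps\langle u,\varphi\rangle_s\le\eps^2[\varphi]^2+\eps\int f_+\varphi\). Thus \(f\le Lu\le f_+\) in \(\Omega\). The boundary estimate \cite[Proposition~1.1]{RS} then yields \(\|u\|_{C^s(\R^n)}\le C\|f\|_{L^\infty}\), and (i) follows.

In the open set \(\{u>0\}\), variations of both signs are admissible. So \(Lu=f\) there, and interior regularity gives (ii).

For \(c<c'\), the difference \(\cT(f-c)-\cT(f-c')\) lies between \((c'-c)\int u[f-c']\) and \((c'-c)\int u[f-c]\). Therefore \(\frac d{dc}\cT(f-c)=-\int u[f-c]\). As \(\cT(f-c)=0\) for \(c\ge\max f\), we obtain (iii).
\end{proof}

We return to \(0<s\le1\) and define the flux. For \(u\in C_c^\infty\), put \(J(u):=u\nabla Lu\). Parts (i) and (iv) of the next lemma are of the kind used in \cite{Lisini}, and part (iii) is a version of the Friedrichs commutator lemma \cite{DL}.

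\begin{lemma}[The flux]\label{lem:flux}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(J\) extends to a continuous quadratic map from \(H^s\) to vector-valued distributions. If \(u\in H^1\cap H^{2s}\), then \(J(u)=\nabla(uLu)-(Lu)\nabla u\).
\item Let \(\eta\in C_c^\infty(\R^n;\R^n)\) equal \(x\) near the origin, and put \(\eta_R=R\eta(\cdot/R)\) for \(R\ge1\). For \(u\in H^s\),
\[
|\langle J(u),\eta_R\rangle|\le C\|u\|_{H^s}^2,\qquad
\lim_{R\to\infty}\langle J(u),\eta_R\rangle=-NE(u).
\]
In particular, if \((1+|x|)J(u)\in L^1\), then
\begin{equation}\label{eq:Pohozaev}
\int x\cdot J(u)=-NE(u).
\end{equation}
\item If \(u\in H^1\cap H^{2s}\) and \(J(u)\in L^1\), then \(J(u*\rho_\eps)\to J(u)\) in \(L^1\).
\item If \(u_r\) is the push-forward of \(u\in H^s\) by the flow of \(\eta\in C_c^\infty(\R^n;\R^n)\), then \(\frac d{dr}E(u_r)=\langle J(u_r),\eta\rangle\).
\end{enumerate}
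\end{lemma}

\begin{proof}
Let \(u\in C_c^\infty\). Passing to Fourier variables and symmetrizing, we find
\[
\langle J(u),\eta\rangle=\frac{i}{2(2\pi)^{2n}}\iint\hat\eta(-k)\cdot\bigl(\xi|\xi|^{2s}+\xi'|\xi'|^{2s}\bigr)\hat u(\xi)\hat u(\xi')\,d\xi\,d\xi',
\]
where \(k=\xi+\xi'\). The vector in parentheses is bounded by
\[
C|k|(|\xi|+|\xi'|)^{2s}\le C|k|(1+|k|)^s(1+|\xi|)^s(1+|\xi'|)^s .
\]
The associated bilinear form is therefore bounded on \(H^s\), with norm at most \(C\int|k|(1+|k|)^s|\hat\eta(k)|\,dk\). This proves (i), the second formula following by density.

The same bound is uniform for \(\eta_R\), \(R\ge1\). It thus suffices to check the limit in (ii) for \(u\in C_c^\infty\). In that case it is the identity \(\int u\,x\cdot\nabla Lu=-NE(u)\), obtained by differentiating the scaling law of \(E\).

For (iii), let \(u\in H^1\) and \(p\in L^2\) be arbitrary, with mollifications \(u^\eps\) and \(p^\eps\). The bilinear expression
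\[
\begin{aligned}
\mathcal R_\eps&:=u^\eps\nabla p^\eps-\bigl(\nabla(up)-p\nabla u\bigr)*\rho_\eps\\
&\phantom{:}=\int\bigl(u^\eps(x)-u(y)\bigr)p(y)\nabla\rho_\eps(x-y)\,dy+(p\nabla u)*\rho_\eps
\end{aligned}
\]
satisfies \(\|\mathcal R_\eps\|_{L^1}\le C\|\nabla u\|_{L^2}\|p\|_{L^2}\), because \(\|u^\eps(\cdot+h)-u\|_{L^2}\le2\eps\|\nabla u\|_{L^2}\) for \(|h|\le\eps\). It tends to zero in \(L^1\) when \(u,p\in C_c^\infty\), hence for all \(u\) and \(p\). Taking \(p=Lu\) gives (iii).

The identity in (iv) is immediate for \(u\in C_c^\infty\). Its integrated form extends to \(H^s\) by (i), since the flow acts on \(H^s\) as a strongly continuous group.
\end{proof}

For \(u\in\cP\cap H^s\), we define
\begin{equation}\label{eq:I}
I_V(u):=\sup_{\eta\in C_c^\infty(\R^n;\R^n)}\Bigl\{2\langle J(u)+u\nabla V,\eta\rangle-\int|\eta|^2u\Bigr\}.
\end{equation}
By the Riesz representation theorem, \(I_V(u)\) is finite if and only if \(J(u)+u\nabla V=u\mathbf w\) for some \(\mathbf w\in L^2(u)\). In that case \(I_V(u)=\int|\mathbf w|^2u\). By Lemma~\ref{lem:flux}(i), \(I_V\) is lower semicontinuous for strong convergence in \(H^s\).

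\section{Comparison of three obstacle problems}\label{sec:comparison}

In this section \(s<1\), \(0<\theta<1\), and
\[
\gamma:=1+2s,\qquad z(x,y):=(1-\theta)x+\theta y .
\]
We first express \(L\) through lengths of subsets of rays. For a bounded continuous \(v\ge0\), \(e\in\Sph\) and \(a>0\), let
\[
S_v(x,e,a):=\{r\ge0:\ v(x+re)^{1/\gamma}\ge ar\}.
\]
This set is compact and contains \(0\). For \(M>0\), put
\[
\Sigma_Mv(x):=\int_{\Sph}\int_0^M\gamma a^{\gamma-1}|S_v(x,e,a)|\,da\,de .
\]
By the layer cake formula,
\begin{equation}\label{eq:layer}
\Sigma_Mv(x)=\int_{\Sph}\int_0^\infty\min\{v(x+re)r^{-\gamma},M^\gamma\}\,dr\,de .
\end{equation}
Finally, define
\[
L_Mv(x):=c_{n,s}\Bigl(\frac{\gamma|\Sph|}{2s}\,M^{2s}\,v(x)^{1/\gamma}-\Sigma_Mv(x)\Bigr).
\]
The divergent term is linear in \(v(x)^{1/\gamma}\). This is the reason for the choice of \(\gamma\).

\begin{lemma}[Truncation by slopes]\label{lem:slopes}
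Let \(v\ge0\) be bounded and continuous.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(v(x)>0\) and \(v\) is \(C^2\) near \(x\), then \(L_Mv(x)\to Lv(x)\) as \(M\to\infty\).
\item If \(v(x)=0\), then \(L_Mv(x)\to-c_{n,s}\int v(x+h)|h|^{-n-2s}\,dh\in[-\infty,0]\).
\end{enumerate}
\end{lemma}

\begin{proof}
Part (ii) follows from \eqref{eq:layer} by monotone convergence.

For (i), fix \(e\), write \(\psi(r)=v(x+re)^{1/\gamma}\), and let \(r_0=\psi(0)/M\). We compare the integrand in \eqref{eq:layer} with the function equal to \(M^\gamma\) for \(r<r_0\) and to \((\psi(r)/r)^\gamma\) for \(r>r_0\). The two differ only if \(Mr\) lies between \(\psi(0)\) and \(\psi(r)\). For such \(r\) we have \(r\le C/M\), so \(|\psi(r)-\psi(0)|\le Cr\) when \(M\) is large. Consequently
\[
|r-r_0|\le CM^{-2},\qquad |\psi(r)/r-M|\le C .
\]
The two integrals thus differ by \(O(M^{-2}M^{\gamma-1})=O(M^{2s-2})\), uniformly in \(e\). The integral of the second function is
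\[
\frac{\gamma}{2s}M^{2s}\psi(0)+\int_{r_0}^\infty\frac{v(x+re)-v(x)}{r^{1+2s}}\,dr .
\]
Integrating in \(e\) gives
\[
L_Mv(x)=c_{n,s}\int_{|h|>r_0}\frac{v(x)-v(x+h)}{|h|^{n+2s}}\,dh+O(M^{2s-2}),
\]
which proves (i).
\end{proof}

\begin{proposition}[Pointwise comparison]\label{prop:comparison}
Let \(f_0,f_1\in C^\infty(\overline\Omega)\) and \(f\in C(\overline\Omega)\) satisfy
\[
f(z(x,y))>(1-\theta)f_0(x)+\theta f_1(y)\qquad\text{for all }x,y\in\overline\Omega .
\]
Whenever \(u[f_0](x)>0\) and \(u[f_1](y)>0\), we have
\[
u[f](z(x,y))^{1/\gamma}\ge(1-\theta)\,u[f_0](x)^{1/\gamma}+\theta\,u[f_1](y)^{1/\gamma}.
\]
\end{proposition}

\begin{proof}
Write \(u_i=u[f_i]\); we may assume that neither vanishes identically. For small \(\delta>0\), put
\[
K_i:=\{u_i\ge\delta\},\qquad v_i:=(u_i-\delta)_+ .
\]
The \(K_i\) are nonempty compact subsets of \(\Omega\), and so is \((1-\theta)K_0+\theta K_1\). Let \(w=u[f]*\rho_\eps\). By Lemma~\ref{lem:obstacle}(i), for all small \(\eps\),
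\begin{equation}\label{eq:strict}
Lw(z(x,y))>(1-\theta)f_0(x)+\theta f_1(y)\qquad\text{on }K_0\times K_1 .
\end{equation}
Set
\[
k:=\max_{K_0\times K_1}\Bigl\{\bigl((1-\theta)v_0(x)^{1/\gamma}+\theta v_1(y)^{1/\gamma}\bigr)^\gamma-w(z(x,y))\Bigr\}.
\]
It is enough to show that \(k\le0\), since we can then let \(\eps\to0\) and \(\delta\to0\).

Suppose that \(k>0\). The function \(v=w+k\) is smooth, bounded and positive, and
\begin{equation}\label{eq:touch}
v(z(x,y))^{1/\gamma}\ge(1-\theta)v_0(x)^{1/\gamma}+\theta v_1(y)^{1/\gamma}\qquad\text{on }K_0\times K_1,
\end{equation}
with equality at some pair \((x_0,x_1)\). Let \(\bar z=z(x_0,x_1)\).

If \(r_i\in S_{v_i}(x_i,e,a)\), then \(x_i+r_ie\in K_i\). Indeed, either \(r_i=0\) or \(v_i(x_i+r_ie)>0\). Hence \eqref{eq:touch} gives
\[
(1-\theta)S_{v_0}(x_0,e,a)+\theta S_{v_1}(x_1,e,a)\subset S_v(\bar z,e,a).
\]
We apply Proposition~\ref{prop:classical}(i) and integrate in \(a\) and \(e\). Together with the equality in \eqref{eq:touch} at \((x_0,x_1)\), this yields
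\begin{equation}\label{eq:LM}
L_Mv(\bar z)\le(1-\theta)L_Mv_0(x_0)+\theta L_Mv_1(x_1).
\end{equation}

Now \(u_i\) is smooth near \(x_i\), and for all \(h\)
\[
v_i(x_i+h)-v_i(x_i)\ge u_i(x_i+h)-u_i(x_i).
\]
Use Lemma~\ref{lem:slopes}(i) if \(u_i(x_i)>\delta\), and Lemma~\ref{lem:slopes}(ii) if \(u_i(x_i)=\delta\). In both cases
\[
\lim_{M\to\infty}L_Mv_i(x_i)\le Lu_i(x_i)=f_i(x_i).
\]
The left side of \eqref{eq:LM} tends to \(Lv(\bar z)=Lw(\bar z)\). This contradicts \eqref{eq:strict}.
\end{proof}

\begin{corollary}[Pr\'ekopa--Leindler inequality for the obstacle problem]\label{cor:PL}
If \(f,f_0,f_1\in C(\overline\Omega)\) satisfy
\begin{equation}\label{eq:admissible}
f(z(x,y))\ge(1-\theta)f_0(x)+\theta f_1(y)\qquad\text{for all }x,y\in\overline\Omega,
\end{equation}
then \(\cT(f)\ge\cT(f_0)^{1-\theta}\,\cT(f_1)^\theta\).
\end{corollary}

\begin{proof}
By the continuity of \(\cT\), we may assume that \(f_0,f_1\) are smooth and that \eqref{eq:admissible} is strict. On \(\R^{n+1}\), define
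\[
H(x,c):=u[f-c](x)\,\mathbf 1_{\{c\ge0\}},\qquad H_i(x,c):=u[f_i-c](x)\,\mathbf 1_{\{c\ge0\}} .
\]
For \(c_0,c_1\ge0\), Proposition~\ref{prop:comparison} applies to \(f_0-c_0\), \(f_1-c_1\) and \(f-(1-\theta)c_0-\theta c_1\). By the inequality of arithmetic and geometric means, the hypothesis of Proposition~\ref{prop:classical}(ii) holds. The three integrals are \(\cT(f)\), \(\cT(f_0)\) and \(\cT(f_1)\) by Lemma~\ref{lem:obstacle}(iii).
\end{proof}

\section{Construction of the coupling}\label{sec:coupling}

Let \(\Pi(\mu,\nu)\) denote the set of couplings of \(\mu\) and \(\nu\). It is convex and narrowly compact.

\begin{proof}[Proof of Theorem~\ref{thm:BM}]
Assume first that \(s<1\) and that \(u_0,u_1\) are supported in a ball \(\Omega\).

For a probability measure \(\mu\) on \(\overline\Omega\), we have
\begin{equation}\label{eq:dual}
E(\mu)\le\sup_{f\in C(\overline\Omega)}\Bigl\{\int f\,d\mu-\cT(f)\Bigr\}.
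\end{equation}
Indeed, if \(\varphi\) is a Schwartz function, then \(\cT(L\varphi)\le E(\varphi)\) by the Cauchy--Schwarz inequality. The supremum is therefore at least \(\int L\varphi\,d\mu-E(\varphi)\). This quantity tends to \(E(\mu)\) when \(\hat\varphi\) runs through smooth truncations of \(\hat\mu\).

Consider the function
\[
(\pi,f)\longmapsto\int f(z(x,y))\,d\pi-\cT(f)
\qquad\text{on }\Pi(u_0,u_1)\times C(\overline\Omega).
\]
It is affine and continuous in \(\pi\), and concave and continuous in \(f\). By the minimax theorem \cite{Sion} and \eqref{eq:dual}, there is a coupling for which
\[
E(u_\theta)\le\sup_f\Bigl\{\min_{\pi\in\Pi(u_0,u_1)}\int f(z(x,y))\,d\pi-\cT(f)\Bigr\}.
\]
By Kantorovich duality \cite[Theorem~1.3]{Villani}, the inner minimum is the supremum of
\begin{equation}\label{eq:value}
(1-\theta)\int f_0u_0+\theta\int f_1u_1
\end{equation}
over all \(f_0,f_1\in C(\overline\Omega)\) satisfying \eqref{eq:admissible}.

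Fix such a pair. Replacing it by \((f_0+\theta k,\ f_1-(1-\theta)k)\), with \(k\in\R\), changes neither \eqref{eq:admissible} nor \eqref{eq:value}, because \(u_0\) and \(u_1\) have the same mass. The continuous function
\[
k\longmapsto\cT(f_0+\theta k)-\cT(f_1-(1-\theta)k)
\]
tends to \(\pm\infty\) as \(k\to\pm\infty\). We may thus assume that \(\cT(f_0)=\cT(f_1)\), and then \(\cT(f_i)\le\cT(f)\) by Corollary~\ref{cor:PL}. Since \(u_i\in\cK\), definition \eqref{eq:T} gives
\[
\int f_iu_i\le E(u_i)+\cT(f_i)\le E(u_i)+\cT(f).
\]
So \eqref{eq:value} is at most \((1-\theta)E(u_0)+\theta E(u_1)+\cT(f)\), and \eqref{eq:BM} follows.

For general \(u_i\), multiply by cutoff functions and normalize the mass. The resulting densities converge to \(u_i\) in \(L^1\cap H^s\), and the corresponding couplings are tight. Any limit point satisfies \eqref{eq:BM} by lower semicontinuity.

Finally, let \(s=1\). Apply the result with exponents \(s_j\uparrow1\), and pass to a narrow limit of the couplings. In the Fourier integrals, the right side of \eqref{eq:BM} converges by dominated convergence, and Fatou's lemma applies to the left side.
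\end{proof}

\section{The entropy production inequality}\label{sec:EEP}

We first differentiate \eqref{eq:BM} at \(\theta=0\).

\begin{proposition}[Tangent inequality]\label{prop:tangent}
Let \(u\in\cP_2\cap H^1\cap H^{2s}\) satisfy \(J(u)=u\mathbf v\) with \(\mathbf v\in L^2(u)\). For every compactly supported \(w\in\cP\cap H^s\), there is \(\pi\in\Pi(u,w)\) such that
\begin{equation}\label{eq:tangent}
E(w)\ge E(u)+\int\mathbf v(x)\cdot(y-x)\,d\pi(x,y).
\end{equation}
\end{proposition}

\begin{proof}
Let \(u^\eps=u*\rho_\eps\) and \(p^\eps=Lu^\eps\). All derivatives of \(p^\eps\) are bounded. For \(0<\theta<1\), let \(\pi_\theta\in\Pi(u^\eps,w)\) and \(u_\theta\) be given by Theorem~\ref{thm:BM}. Since \(E\) is a nonnegative quadratic form,
\[
\begin{aligned}
\theta\bigl(E(w)-E(u^\eps)\bigr)&\ge E(u_\theta)-E(u^\eps)\ge\int p^\eps\,(u_\theta-u^\eps)\\
&=\int\bigl(p^\eps(x+\theta(y-x))-p^\eps(x)\bigr)\,d\pi_\theta .
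\end{aligned}
\]
Divide by \(\theta\), and let \(\theta\to0\) along a sequence for which \(\pi_\theta\) converges to some \(\pi^\eps\). The marginals are fixed elements of \(\cP_2\), so
\[
E(w)\ge E(u^\eps)+\int\nabla p^\eps(x)\cdot(y-x)\,d\pi^\eps .
\]
Let \(b^\eps(x)\) be the conditional mean of \(y\) given \(x\) under \(\pi^\eps\), set to zero where \(u^\eps=0\). By \eqref{eq:Pohozaev}, the last inequality reads
\begin{equation}\label{eq:tangenteps}
E(w)\ge(1+N)E(u^\eps)+\int J(u^\eps)\cdot b^\eps\,dx .
\end{equation}

The functions \(b^\eps\) are uniformly bounded, because \(w\) has compact support. Along a sequence \(\eps\to0\), we have \(b^\eps\to b\) weakly-\(*\) in \(L^\infty\) and \(\pi^\eps\to\pi\in\Pi(u,w)\) narrowly. As \(u^\eps\to u\) in \(L^1\), every \(\varphi\in C_c(\R^n)\) satisfies
\[
\int\varphi(x)\,y\,d\pi=\lim\int\varphi\,b^\eps u^\eps=\int\varphi\,b\,u .
\]
Thus \(b\) is the conditional mean for \(\pi\). By Lemma~\ref{lem:flux}(iii), \(J(u^\eps)\to u\mathbf v\) strongly in \(L^1\). We may therefore pass to the limit in \eqref{eq:tangenteps} and obtain
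\[
E(w)\ge(1+N)E(u)+\int\mathbf v(x)\cdot y\,d\pi .
\]
Since \(NE(u)=-\int x\cdot\mathbf v\,u\) by \eqref{eq:Pohozaev}, this is \eqref{eq:tangent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EEP}]
The minimizer \(u_V\) exists by tightness and lower semicontinuity. For \(u\in\cP_2\cap H^s\) and \(0<\theta<1\),
\[
F_V\bigl((1-\theta)u_V+\theta u\bigr)=(1-\theta)F_V(u_V)+\theta F_V(u)-\tfrac12\theta(1-\theta)[u-u_V]^2 .
\]
Next, apply Theorem~\ref{thm:BM} to \(u_V\) and \(u\). By \eqref{eq:V} and \(\int|x-y|^2\,d\pi\ge W_2^2(u,u_V)\),
\[
F_V(u_\theta)\le(1-\theta)F_V(u_V)+\theta F_V(u)-\tfrac\lambda2\theta(1-\theta)W_2^2(u,u_V).
\]
Both left sides are at least \(F_V(u_V)\). Dividing by \(\theta\) and letting \(\theta\to0\) gives \eqref{eq:lower}, and with it the uniqueness of \(u_V\).

To prove \eqref{eq:EEP}, we may assume that \(J(u)+u\nabla V=u\mathbf w\) with \(\mathbf w\in L^2(u)\). The gradient of \(V\) grows at most linearly, so Proposition~\ref{prop:tangent} applies with \(\mathbf v=\mathbf w-\nabla V\). Integrate
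\[
V(y)\ge V(x)+\nabla V(x)\cdot(y-x)+\tfrac\lambda2|y-x|^2
\]
against \(\pi\) and add the result to \eqref{eq:tangent}. For every compactly supported \(w\in\cP\cap H^s\), we obtain
\[
F_V(w)-F_V(u)\ge\int\Bigl(\mathbf w(x)\cdot(y-x)+\tfrac\lambda2|y-x|^2\Bigr)d\pi\ge-\frac1{2\lambda}I_V(u).
\]
Normalized cutoffs of \(u_V\) have free energy tending to \(F_V(u_V)\). This proves \eqref{eq:EEP}.
\end{proof}

We now identify \(u_V\) for \(V=\frac12\langle Ax,x\rangle\). If \(s<1\), then \cite[Theorem~1.1]{Kitano} and its proof provide, for each \(c>0\), a function \(u=K(1-\langle Bx,x\rangle)_+^{1+s}\) such that
\[
Lu+V\ge c\quad\text{in }\R^n,\qquad Lu+V=c\quad\text{in }\{u>0\}.
\]
If \(s=1\) and \(A\) is a multiple of the identity, the same holds almost everywhere by direct computation. In these cases the mass of \(u\) is a positive power of \(c\) times a constant, so we can make it equal to one. For \(w\in\cP_2\cap H^s\), we then have
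\[
F_V(w)-F_V(u)\ge\int(Lu+V)(w-u)\ge0 .
\]
Hence \(u=u_V\).

Let \(\cU(t)\) be the minimizer for the potential \(\frac\beta{2t}|x|^2\). By scaling, it has the form \eqref{eq:source}. Minimality under dilations gives the second identity in
\begin{equation}\label{eq:scaling}
E(\cU(t))=t^{-N\beta}E(\cU(1)),\qquad \frac\beta t\,m_2(\cU(t))=NE(\cU(t)).
\end{equation}

\begin{corollary}[Scale-invariant form]\label{cor:invariant}
Every \(u\in\cP_2\cap H^1\cap H^{2s}\) satisfies
\[
I_0(u)\ge\frac{N\beta}{T(u)}\,E(u),
\qquad\text{where }T(u):=\Bigl(\frac{E(\cU(1))}{E(u)}\Bigr)^{1/(N\beta)} .
\]
\end{corollary}

\begin{proof}
We may assume that \(I_0(u)<\infty\). Let \(T=T(u)\), \(\lambda=\beta/T\) and \(V=\frac\lambda2|x|^2\). Then \(u_V=\cU(T)\) has the same energy as \(u\), and \(F_V(u_V)=(1+\frac N2)E(u)\) by \eqref{eq:scaling}. By \eqref{eq:Pohozaev},
\[
I_V(u)=I_0(u)-2\lambda NE(u)+\lambda^2m_2(u).
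\]
When these expressions are inserted in \eqref{eq:EEP}, the second moments cancel and leave \(I_0(u)\ge\lambda NE(u)\).
\end{proof}

\section{Long-time behavior of the thin film equation}\label{sec:film}

In this section \(V\) either vanishes or satisfies \eqref{eq:V}, and we write \(F=F_V\) and \(I=I_V\). In both cases \(V\) and \(x\cdot\nabla V\) are bounded below.

\begin{definition}[Dissipative solutions]\label{def:solution}
A dissipative solution of \eqref{eq:film} with initial datum \(\mu_0\in\cP_2\) is a narrowly continuous curve \(u:(0,\infty)\to\cP_2\cap H^s\), with \(W_2(u(t),\mu_0)\to0\) as \(t\downarrow0\), that has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(u(t)\in H^1\cap H^{2s}\) for almost every \(t\).
\item For \(t_1=0\), with \(u(0):=\mu_0\), and for almost every \(t_1>0\),
\begin{equation}\label{eq:energy}
F(u(t_2))+\int_{t_1}^{t_2}I(u(t))\,dt\le F(u(t_1))\qquad\text{for all }t_2>t_1 .
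\end{equation}
\item \(\partial_tu=\dv(J(u)+u\nabla V)\) in the sense of distributions.
\end{enumerate}
\end{definition}

The case \(t_1=0\) of (ii) is void if \(E(\mu_0)=\infty\). By (ii), the curve is locally bounded in \(H^s\) on \((0,\infty)\), so (iii) is meaningful.

Suppose that a narrowly continuous curve in \(\cP_2\) satisfies (iii) on \([t_1,t_2]\) and is bounded there in \(H^s\). If \(V\ne0\), suppose also that its second moments are bounded. Test (iii) with \(R^2\varphi(\cdot/R)\), where \(\varphi\in C_c^\infty\) equals \(|x|^2/2\) near the origin, and let \(R\to\infty\). Lemma~\ref{lem:flux}(ii) and dominated convergence give
\begin{equation}\label{eq:virial}
m_2(u(t_2))-m_2(u(t_1))=2\int_{t_1}^{t_2}\Bigl(NE(u)-\int x\cdot\nabla V\,u\Bigr)dt .
\end{equation}

The existence proof below uses the standard methods of \cite{AGS,MMS,Lisini}. We include it because we need \eqref{eq:energy} from almost every initial time.

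\begin{proposition}[Existence]\label{prop:existence}
For every \(u_0\in\cP_2\cap H^s\) there is a dissipative solution with initial datum \(u_0\).
\end{proposition}

\begin{proof}
\emph{Step 1: a single minimization.}
Given \(u\in\cP_2\cap H^s\) and \(\sigma>0\), let \(v\) be the minimizer of \(F+W_2^2(\cdot,u)/(2\sigma)\). Let \(\Phi\) be the optimal map from \(v\) to \(u\). Varying \(v\) along smooth flows and using Lemma~\ref{lem:flux}(iv), we get
\begin{equation}\label{eq:EL}
J(v)+v\nabla V=v\,\frac{\Phi-\mathrm{id}}\sigma,\qquad I(v)=\frac{W_2^2(v,u)}{\sigma^2}.
\end{equation}
Since \(m_2(u)=\int|\Phi|^2v\), it follows from \eqref{eq:EL} and \eqref{eq:Pohozaev} that
\begin{equation}\label{eq:discretevirial}
m_2(v)-m_2(u)\le2\sigma\Bigl(NE(v)-\int x\cdot\nabla V\,v\Bigr).
\end{equation}

Let \(\cH(v)=\int v\log v\), which is finite on \(\cP_2\cap L^2\), and let \(v_r=e^{r\Delta}v\). The heat flow satisfies
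\[
W_2^2(v_r,u)-W_2^2(v,u)\le2r\bigl(\cH(u)-\cH(v_r)\bigr);
\]
see \cite[Chapter~11]{AGS}. Also \(\frac d{dr}F(v_r)\le-[\nabla v_r]^2+\|\Delta V\|_{L^\infty}\). Comparing \(v\) with \(v_r\) and letting \(r\to0\), we obtain
\begin{equation}\label{eq:entropy}
\sigma[\nabla v]^2\le\cH(u)-\cH(v)+\sigma\|\Delta V\|_{L^\infty}.
\end{equation}

\emph{Step 2: the limit equation.}
Starting from \(u^0=u_0\), iterate Step 1 with \(\sigma=\tau\) to get \(u^1,u^2,\dots\). Put \(\bar u_\tau(t)=u^k\) for \((k-1)\tau<t\le k\tau\). The sequence \(F(u^k)\) is nonincreasing, and \(\sum_kW_2^2(u^k,u^{k-1})\le C\tau\). Therefore
\[
W_2(\bar u_\tau(t),\bar u_\tau(t'))\le C(|t-t'|+\tau)^{1/2}.
\]
Along a sequence \(\tau\to0\), the measures \(\bar u_\tau(t)\) converge narrowly for every \(t\) to a \(W_2\)-continuous curve \(u\) with \(u(0)=u_0\). They are bounded in \(H^s\), so they also converge in \(L^2\).

The entropy is bounded below by \(-C(1+m_2)\). Summing \eqref{eq:entropy} thus bounds \(\bar u_\tau\) in \(L^2(0,t;H^{1+s})\) for every \(t\). This gives property (i). By interpolation, \(\bar u_\tau\to u\) in \(L^2(0,t;H^s)\). After passing to a subsequence, \(\bar u_\tau(t)\to u(t)\) in \(H^s\) for almost every \(t\).

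For \(\varphi\in C_c^\infty\), Taylor's formula and \eqref{eq:EL} give
\[
\Bigl|\int\varphi\,(u^k-u^{k-1})+\tau\bigl\langle J(u^k)+u^k\nabla V,\nabla\varphi\bigr\rangle\Bigr|\le C_\varphi W_2^2(u^k,u^{k-1}).
\]
Summing and using Lemma~\ref{lem:flux}(i), we obtain property (iii).

\emph{Step 3: convergence of the free energy.}
Sum \eqref{eq:discretevirial}, apply Fatou's lemma to the term containing \(x\cdot\nabla V\), and compare with \eqref{eq:virial}. The result is
\[
\limsup m_2(\bar u_\tau(t))\le m_2(u(t)).
\]
Hence \(\bar u_\tau(t)\to u(t)\) in \(W_2\) for every \(t\). Consequently \(F(\bar u_\tau(t))\to F(u(t))\) for all \(t\) in a set \(G\) of full measure, and \(F(u(\cdot))\) is nonincreasing on \(G\).

\emph{Step 4: the energy inequality.}
For \(t=(k-1)\tau+\sigma\) with \(0<\sigma\le\tau\), let \(\tilde u_\tau(t)\) be the minimizer from Step 1 with datum \(u^{k-1}\) and step \(\sigma\). De Giorgi's identity \cite[Theorem~3.1.4]{AGS} states that
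\[
F(u^k)+\frac{W_2^2(u^k,u^{k-1})}{2\tau}+\int_0^\tau\frac{W_2^2(\tilde u_\tau((k-1)\tau+\sigma),u^{k-1})}{2\sigma^2}\,d\sigma=F(u^{k-1}).
\]
By \eqref{eq:EL}, for \(j<l\) this gives
\begin{equation}\label{eq:DeGiorgi}
F(u^l)+\frac12\int_{j\tau}^{l\tau}\bigl(I(\bar u_\tau)+I(\tilde u_\tau)\bigr)\,dt=F(u^j).
\end{equation}

We have \(W_2^2(\tilde u_\tau(t),u^{k-1})\le C\tau\), so \(\tilde u_\tau(t)\to u(t)\) in \(W_2\) and in \(L^2\). If \(t'\in G\) and \(t'<t\), then \(F(\tilde u_\tau(t))\le F(\bar u_\tau(t'))\) for small \(\tau\). At every continuity point \(t\in G\) of \(F(u(\cdot))|_G\), it follows that \(\limsup F(\tilde u_\tau(t))\le F(u(t))\). Thus \(\tilde u_\tau(t)\to u(t)\) in \(H^s\) for almost every \(t\).

The lower semicontinuity of \(F\) and \(I\), together with Fatou's lemma, now turns \eqref{eq:DeGiorgi} into \eqref{eq:energy} for \(t_1\in G\cup\{0\}\).
\end{proof}

Given a dissipative solution, define
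\[
\mathcal F(t):=\inf\{F(u(t_1)):\ t_1<t,\ \text{\eqref{eq:energy} holds for }t_1\}.
\]
This function is finite and nonincreasing on \((0,\infty)\), and \(F(u(t))\le\mathcal F(t)\le F(\mu_0)\) for every \(t\). Moreover, \eqref{eq:energy} gives
\begin{equation}\label{eq:ODE}
\mathcal F(t)=F(u(t))\quad\text{and}\quad\mathcal F'(t)\le-I(u(t))\qquad\text{for almost every }t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:confined}]
By \eqref{eq:ODE} and \eqref{eq:EEP},
\[
\mathcal F'\le-2\lambda\bigl(\mathcal F-F(u_V)\bigr)\qquad\text{almost everywhere}.
\]
The singular part of the derivative of \(\mathcal F\) is nonpositive. Hence \(e^{2\lambda t}(\mathcal F(t)-F(u_V))\) is nonincreasing, which proves the estimate. The quadratic case of \(u_V\) was identified in Section~\ref{sec:EEP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:source}]
Here \(F=E\). The positive function
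\[
T(t):=\bigl(E(\cU(1))/\mathcal F(t)\bigr)^{1/(N\beta)}
\]
is nondecreasing. By \eqref{eq:ODE} and Corollary~\ref{cor:invariant}, \(T'\ge1\) almost everywhere. Thus \(T(t)\ge t\), and \eqref{eq:scaling} gives
\[
E(u(t))\le E(\cU(t)).
\]
Insert this bound in \eqref{eq:virial} and let \(t_1\downarrow0\). Since \(1-N\beta=2\beta\), we obtain from \eqref{eq:scaling}
\[
m_2(u(t))\le m_2(\mu_0)+2N\int_0^tE(\cU(t'))\,dt'=m_2(\mu_0)+m_2(\cU(t)).
\]

Fix \(t\), and let \(\lambda=\beta/t\) and \(V_t=\frac\lambda2|x|^2\). The minimizer of \(F_{V_t}\) is \(\cU(t)\), and the last two displays give
\[
F_{V_t}(u(t))-F_{V_t}(\cU(t))\le\tfrac\lambda2\,m_2(\mu_0).
\]
The bounds for \(W_2(u(t),\cU(t))\) and \([u(t)-\cU(t)]\) now follow from \eqref{eq:lower}.

Finally, \(g=u(t)-\cU(t)\) has integral zero and is nonnegative outside the ball of radius \(Rt^\beta\). By \eqref{eq:Nash},
\[
\|g\|_{L^1}=2\int g_-\le Ct^{n\beta/2}\|g\|_{L^2}\le Ct^{n\beta/2}[g]^{n/N}\|g\|_{L^1}^{2s/N}.
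\]
Therefore \(\|g\|_{L^1}\le Ct^{N\beta/2}[g]\le C\,m_2(\mu_0)^{1/2}t^{-\beta}\).
\end{proof}

It remains to verify Remark~\ref{rem:sharp}. Step 1 of Proposition~\ref{prop:existence}, applied with \(u=v=u_V\), shows that \(u_V\in H^{1+s}\) and \(J(u_V)=-u_V\nabla V\).

Let \(V=\frac12\langle Ax,x\rangle\), so that \(u_V\) is even. Let \(b\ne0\) be an eigenvector for the least eigenvalue \(\lambda\) of \(A\). Then \(u(t)=u_V(\cdot-e^{-\lambda t}b)\) satisfies
\[
F_V(u(t))-F_V(u_V)=\tfrac\lambda2|b|^2e^{-2\lambda t},\qquad I_V(u(t))=\lambda^2|b|^2e^{-2\lambda t},
\]
and it is a dissipative solution. It gives equality in \eqref{eq:EEP} and in Theorem~\ref{thm:confined}.

Similarly, \(J(\cU(t))=-\frac\beta t\,x\,\cU(t)\), so \eqref{eq:scaling} gives \(I_0(\cU(t))=-\frac d{dt}E(\cU(t))\). Hence \(\cU(\cdot-b,t)\) is a dissipative solution with \(V=0\) and initial datum \(\delta_b\). It gives equality in \eqref{eq:source1}. By scaling, as \(t\to\infty\), its distance from \(\cU(t)\) is of order \(t^{-1/2}\) in the seminorm \([\,\cdot\,]\) and of order \(t^{-\beta}\) in \(L^1\).

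\section{Beyond linear mobility}\label{sec:beyond}

The coupling in Theorem~\ref{thm:BM} depends on \(\theta\) and need not be optimal for \(W_2\). For this reason we obtain no contraction between two arbitrary solutions. We prove uniqueness only for Dirac data, and we do not claim the convergence results for weak solutions that violate \eqref{eq:energy}.

Two restrictions are essential to the method. The Wasserstein structure requires the mobility in \eqref{eq:film} to be linear in \(u\), whereas the hydraulic fracture model of \cite{IM} has mobility \(u^3\). The comparison in Section~\ref{sec:comparison} uses the sign of the kernel of \(L\), which is lost for \(s>1\). We do not know whether \eqref{eq:BM} holds for any \(s>1\).

\end{document}
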